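\documentclass[reqno]{amsart}

\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\s}{\subseteq}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}
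\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Nahm equations and a non-abelian Gibbons--Hawking theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every compact connected Lie group $K$, we classify the complete hyperk\"ahler manifolds of dimension $4\dim K$ with a tri-Hamiltonian action of $K\times K$ having $K$ as an orbit. In particular, all such structures on $T^*K_\C$ come from the Nahm equations.
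\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Let $K$ be a compact connected Lie group, with Lie algebra $\fk$ and complexification $G$. Kronheimer \cite{kro88} showed that the moduli space $\M$ of $\fk$-valued solutions on $[0,1]$ to the Nahm equations
$$\dot A_a+[A_0,A_a]+[A_b,A_c]=0,\qquad (a,b,c)\text{ a cyclic permutation of }(1,2,3),$$
is isomorphic to $T^*G$. Each invariant inner product on $\fk$ thus gives a complete hyperk\"ahler structure on $T^*G$, and the action of $K\times K$ is \emph{tri-Hamiltonian}: it preserves the structure and has an equivariant hyperk\"ahler moment map \cite{dan96}. Many complete hyperk\"ahler manifolds arise as quotients of this one, and Mayrand's Kempf--Ness type theorem \cite{may19} identifies them with quasi-projective varieties.

This paper is about the converse problem: to find \emph{all} complete hyperk\"ahler manifolds with the dimension and the symmetry of $T^*G$. When $K$ is a torus, these are hypertoric manifolds. They were classified by Bielawski \cite{bie99} and Dancer--Swann \cite{dan17} in terms of Gibbons--Hawking potentials, a result which plays the part of Delzant's theorem in hyperk\"ahler geometry. For non-abelian groups, the classification theorems known to us require cohomogeneity one \cite{dan97} or a locally transitive complexified action \cite{bie97b}, and neither condition holds on $T^*G$. There are also Torelli theorems \cite{kro89,kot26}, but they prescribe the geometry at infinity.

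We solve the problem for every $K$, with no hypothesis on the topology, the complex structures, or the asymptotics. The answer is Theorem \ref{main} below. Its first consequence is that completeness forces the Nahm equations:

\begin{theorem}\label{kron}
Every complete hyperk\"ahler structure on the smooth manifold $T^*G$ for which the action of $K\times K$ is tri-Hamiltonian is equivariantly isomorphic to Kronheimer's, for some invariant inner product on $\fk$.
\end{theorem}

The same method characterizes the quotients of $\M$ by symmetric subgroups:

\begin{theorem}\label{symm}
Let $K$ be simply connected and let $H\s K$ be the fixed group of an involution. Every complete $K$-invariant hyperk\"ahler structure on the smooth manifold $T^*(G/H_\C)$ with exact K\"ahler forms is equivariantly isomorphic to the hyperk\"ahler quotient of $\M$ by $1\times H$ at level zero, for some invariant inner product on $\fk$.
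\end{theorem}

Exactness is automatic if $K/H$ has no Hermitian factor, since then $b_2(K/H)=0$.

\subsection{Hyperk\"ahler envelopes}\label{envelopes}

We write hyperk\"ahler structures as $(g,I_1,I_2,I_3)$, with K\"ahler forms $\omega_a$. A moment map satisfies $\nabla\mu_a^X=I_aX^\#$, where $X^\#$ is the vector field generated by $X$. For a subgroup $L\s K$, we denote its diagonal copy in $K\times K$ by $\Delta L$.

\begin{definition}
An \emph{envelope} of $K$ is a connected complete hyperk\"ahler manifold $M$ of real dimension $4\dim K$, with a tri-Hamiltonian action of $K\times K$ and a base point $p$ whose stabilizer is $\Delta K$. An isomorphism of envelopes is an equivariant isometry preserving $I_1,I_2,I_3$ and the base point.
\end{definition}

The value of the moment map at $p$ is central, so we normalize it to be zero, and we write $\mu=(\mu^+,-\mu^-)$. The orbit of $p$ is then isotropic for each $\omega_a$, so $q\otimes X\mapsto q(X,0)^\#_p$ is a $\Delta K$-equivariant isomorphism $\H\otimes\fk\to T_pM$.

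Fix a maximal torus $T\s K$, with Lie algebra $\ft$, cocharacter lattice $\Lambda\s\ft$, and Weyl group $W$. The \emph{section} of $M$ is the component $\Sigma$ through $p$ of the fixed set of $\Delta T$. It is a complete, totally geodesic hyperk\"ahler submanifold with $T_p\Sigma=\H\otimes\ft$. The torus $T=T\times1$ acts on it, freely at $p$, with moment map $\mu^+=\mu^-:\Sigma\to\ft^*\otimes\R^3$. So $\Sigma$ is covered by the abelian classification, which we now recall. A \emph{flat} is a subspace
$$\Pi(u,\lambda)\coloneqq\{\tau\in\ft^*\otimes\R^3:\tau(u)=\lambda\},$$
where $\lambda\in\R^3$ and the \emph{normal} $u\in\Lambda$ is primitive.

\begin{theorem}[Bielawski \cite{bie99}, Dancer--Swann \cite{dan17}]\label{toric}
Let $\Sigma$ be a connected complete hyperk\"ahler manifold of dimension $4\dim T$ with an effective tri-Hamiltonian action of $T$. The moment map induces a homeomorphism $\Sigma/T\to\ft^*\otimes\R^3$. There is a countable set $\F$ of flats such that the normals of the flats through any point $\tau$ are part of a basis of $\Lambda$, and the stabilizer of the orbit over $\tau$ is the subtorus they generate. Away from the flats, the inverse $V(\tau)\in S^2\ft$ of the inner product $g(X^\#,Y^\#)$ on $\ft$ is
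\begin{equation}\label{potential}
V(\tau)=Q+\frac12\sum_{\Pi(u,\lambda)\in\F}\frac{u\otimes u}{|\tau(u)-\lambda|}
\end{equation}
for a constant $Q\ge0$. The potential $V$ determines the hyperk\"ahler structure and the action near a free orbit.\qed
\end{theorem}

For the section of an envelope, no flat contains $0$, and the diagonal action of the normalizer of $T$ shows that $Q$ and $\F$ are $W$-invariant. So $(Q,\F)$ is a datum in the following sense.

\begin{definition}\label{datum}
A \emph{datum} for $K$ consists of a positive semidefinite $Q\in(S^2\ft)^W$ and a countable $W$-invariant set $\F$ of flats not containing $0$, such that:
\begin{itemize}
\item[(a)] if distinct flats in $\F$ have a common point, their normals are part of a basis of $\Lambda$;
\item[(b)] $\sum_{\F}|\lambda|^{-1}<\infty$, and the value $V(0)$ of \eqref{potential} is positive definite.
\end{itemize}
\end{definition}

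Flats with linearly independent normals always meet. By (a), every normal therefore has coordinates in $\{0,\pm1\}$ with respect to any maximal independent set of normals. In particular, only finitely many normals occur.

Our main result is a non-linear analogue of Chevalley's restriction theorem.

\begin{theorem}\label{main}
For every compact connected Lie group $K$, restriction to the section is a bijection from the isomorphism classes of envelopes of $K$ to the data for $K$.
\end{theorem}

Kronheimer's space $\M$ is an envelope. Its section consists of the constant $\ft$-valued solutions, and its datum is $(Q,\emptyset)$, where $Q^{-1}$ is the chosen inner product on $\ft$. Since $K\times1$ acts freely on $T^*G$, a structure as in Theorem \ref{kron} has no flats. Thus Theorem \ref{kron} follows from the injectivity in Theorem \ref{main}.

The proof of surjectivity is constructive. Each $W$-orbit of flats, with normals $Wu$, determines a normal subgroup $K_u\s K$ from the following table. It is realized by an envelope of $K_u$, which we call a \emph{block}. The last column gives the block in a generic complex structure.
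\begin{equation}\label{table}
\begin{array}{l|l|l}
K_u & Wu & \text{block}\\ \hline
\U(n) & \{e_i\} & T^*\Mat_n(\C)\\
\PU(n) & \text{the images of the }e_i & \text{a reduction of }T^*\Mat_n(\C)\text{ by }\C^*\\
\SO(n),\ n\ge3 & \{\pm e_i\} & \SO(2n,\C)/\GL(n,\C)\\
\Sp(n) & \{\pm e_i\} & \Sp(4n,\C)/\GL(2n,\C)\\
\SU(3) & \text{the coroots} & \text{a Slodowy slice of an orbit in }\fe_6\\
G_2 & \text{the short coroots} & \text{a Slodowy slice of an orbit in }\fe_8
\end{array}
\end{equation}
An envelope with finitely many flats is a hyperk\"ahler quotient of a product of blocks and one space of Kronheimer's type. All other envelopes are smooth limits of these.

\begin{example}
If $K$ is simple and is not in the table, then $T^*G$ is its only envelope up to scale. This applies to $\SU(n)$ for $n\ge4$, to $\Spin(n)$ for $n\ge7$, and to $F_4$, $E_6$, $E_7$, $E_8$. By contrast, $G_2$ has infinite-dimensional families of envelopes, all of dimension $56$. One may take any $Q\ge 0$ and any non-zero $\lambda_1,\lambda_2,\ldots\in\R^3$ such that $\sum|\lambda_j|^{-1}<\infty$, $\lambda_i\ne\pm\lambda_j$ for $i\ne j$, and $\lambda_i\pm\lambda_j\pm\lambda_k\neq0$ for all $i,j,k$.
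\end{example}

The closest earlier work is that of Bielawski--Foscolo \cite{bf23}, and the idea that Weyl-invariant hypertoric data should index spaces of this dimension is theirs. They construct affine $G\times G$-varieties and twistor spaces from such data, obtain pseudo-hyperk\"ahler metrics, and raise the question of completeness, which they address in several cases by finite-dimensional constructions. We do not use their twistor spaces. For $K=\U(n)$, attaching the first block is the non-abelian modification of Dancer--Swann \cite{dan10}, and chains of such blocks occur in Cherkis' bows \cite{che11}. The passage to infinitely many blocks follows Goto's idea in the abelian case \cite{got94}. The blocks themselves are instances of known constructions. What we add is the uniqueness theorem, the fact that the table is exhaustive, and the realization of every datum.

\subsection{Organization of the paper}

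Section \ref{uniqueness} contains the proofs of the injectivity in Theorem \ref{main} and of Theorem \ref{symm}. Section \ref{existence} constructs the blocks and glues them, which gives the surjectivity.

\section{Uniqueness theorems}\label{uniqueness}

We first complexify the action. We then show that the section determines the Taylor series of the metric at the base point, and pass from local to global isomorphisms. Once a complex structure is chosen, we rotate the triple so that it is $I_1$, and we write $\xi_\C\coloneqq\xi_2+i\xi_3$ for any triple $\xi$.

\subsection{Complexifying the action}

The following argument is modelled on Liu's proof of the three-circle theorem for K\"ahler manifolds \cite{liu16}.

\begin{proposition}\label{integrable}
A tri-Hamiltonian action of a compact connected Lie group $U$ on a connected complete hyperk\"ahler manifold extends to a holomorphic action of $U_\C$, for each of the complex structures.
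\end{proposition}

\begin{proof}
Fix $X\in\fu$, let $\nu\coloneqq\mu^X:M\to\R^3$, and let $r$ be the distance from a point. For a unit tangent vector $v$, let $\Delta_v$ denote the trace of the Hessian on $\H v$.

The Hessian of $\nu_a$ is $I_a\nabla X^\#$. It anticommutes with $I_b$ for $b\ne a$, so $\Delta_v\nu_a=0$. In particular, $\nu$ is harmonic. The projections of the gradients $I_aX^\#$ to $\H v$ are orthogonal and of equal length. Since $1/|x|$ is harmonic on $\R^3\setminus\{0\}$, we get $\Delta_v(1/|\nu|)=0$ wherever $\nu\ne0$.

The restriction of the curvature tensor to $\H v$ is a four-dimensional hyperk\"ahler curvature tensor, so it is Ricci-flat. Hence the sectional curvatures of the three planes $v\wedge I_av$ add up to zero. Along a minimizing geodesic $\gamma$ with final velocity $v$, the second variation formula for the fields $(t/r)I_a\dot\gamma$ now gives $\Delta_vr\le3/r$. Thus $\Delta_vr^{-2-\delta}>0$ for every $\delta>0$. At a cut point, the same strict inequality holds with $r$ replaced by the upper barrier $\e+d(\gamma(\e),\cdot)$ for small $\e$.

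Choose $c>0$ with $c|\nu|\le1$ on $\{r\le1\}$. If $1/|\nu|-cr^{-2-\delta}$ were negative somewhere on $\{r\ge1\}$, it would attain a negative minimum at a point where $r>1$ and $\nu\ne0$. This contradicts the two computations above. Letting $\delta\to0$, we obtain $c|\nu|\le r^2$ on $\{r\ge1\}$.

The gradient estimate of Cheng--Yau \cite{cy75} gives $|X^\#|=|\nabla\nu_1|\le C(1+r)$. So $I_1X^\#$ is complete. By Palais' theorem \cite{pal57}, the action of $\fu_\C$ integrates to the universal cover of $U_\C$. It descends to $U_\C$ because $\pi_1(U)=\pi_1(U_\C)$.
\end{proof}

\begin{remark}
In particular, the integrability hypothesis in Mayrand's stratification theorem \cite{may22} is automatic for complete manifolds.
\end{remark}

\begin{lemma}\label{dense}
Let $M$ be an envelope, and let $M^{\mathrm{rs}}$ be the set where $\mu^+_\C$ and $\mu^-_\C$ are regular semisimple. Then $M^{\mathrm{rs}}$ is dense, and it equals $(G\times G)\cdot(\Sigma\cap M^{\mathrm{rs}})$.
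\end{lemma}

\begin{proof}
The set $M^{\mathrm{rs}}$ meets $\Sigma$ and has analytic complement, so it is dense and connected. Let $Y\coloneqq M^{\mathrm{rs}}\cap\mu_\C^{-1}(\ft_\C^*\times\ft_\C^*)$ and let $N$ be the normalizer of $T_\C$. By equivariance, $M^{\mathrm{rs}}=G^2\times_{N^2}Y$, and $Y$ is a complex submanifold of dimension $2\dim T$. So $\Sigma\cap M^{\mathrm{rs}}$ is open and closed in $Y$. It is $T_\C^2$-invariant, so it has finitely many $N^2$-translates. Hence its $G^2$-saturation is open and closed in $M^{\mathrm{rs}}$.
\end{proof}

\subsection{Jets at an isotropic orbit}\label{jetsection}

Let $U$ be a compact connected Lie group and $H$ a closed subgroup. Let $\fp$ be an $H$-invariant complement to $\fh$ in $\fu$, and let $\fa\s\fp$ be a subspace which meets every $H$-orbit. Then an $H$-invariant symmetric multilinear form on $\fp$ is zero as soon as it is zero on $\fa$.

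Consider a hyperk\"ahler manifold $M$ of dimension $4\dim\fp$ with a tri-Hamiltonian action of $U$, and a point $p\in\mu^{-1}(0)$ with stabilizer $H$. As in \S\ref{envelopes}, we identify $T_pM$ with $\H\otimes\fp$, the four copies of $\fp$ being orthogonal. We obtain $H$-invariant tensors
\begin{equation}\label{tensors}
g_p(v,w),\qquad g_p(\nabla_vX^\#,w),\qquad(\nabla^kR)_p\quad(k\ge0),
\end{equation}
where $X\in\fp$ and $R$ is the curvature, viewed as a covariant $4$-tensor.

\begin{proposition}\label{jets}
Let $(M,p)$ and $(M',p')$ be two such manifolds. Suppose that their tensors \eqref{tensors} agree whenever $X\in\fa$ and all other arguments are in $\H\otimes\fa$. Then $\exp_{p'}\circ\exp_p^{-1}$ is an isometry near $p$ which preserves $I_1,I_2,I_3$ and the vector fields $X^\#$ for all $X\in\fu$.
\end{proposition}

\begin{proof}
We show that the tensors \eqref{tensors} agree on all arguments. This is clear for $g_p$.

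For $X\in\fu$, let $D_X$ be the difference of the two endomorphisms $(\nabla X^\#)_p$ of $\H\otimes\fp$. It is skew and $\H$-linear. It vanishes for $X\in\fh$, since the isotropy representations agree. For $X,Y\in\fp$, the values of $[X^\#,Y^\#]$ at the base points agree, so $D_XY=D_YX$. On $\fp^3$, the form $g(D_XY,Z)$ is symmetric in $X,Y$ and skew in $Y,Z$, so it is zero. The form $g(D_XY,I_aZ)$ is symmetric in both pairs. It is invariant and vanishes on $\fa$, so it is zero too. Hence $D_X=0$.

Now suppose that the tensors $(\nabla^jR)_p$ agree for $j<k$, and let $D$ be the difference of the tensors $(\nabla^kR)_p$. Killing fields satisfy
$$\nabla_v(\nabla X^\#)=R(v,X^\#),\qquad R(X^\#,Y^\#)=\nabla[X^\#,Y^\#]+[\nabla X^\#,\nabla Y^\#].$$
By the first identity, the covariant derivatives of each $X^\#$ at the base points agree up to order $k+1$. Differentiating the second identity $k$ times and subtracting, we find
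\begin{equation}\label{vanish}
D(v_1,\ldots,v_k;X,Y,\cdot,\cdot)=0\qquad\text{for all }X,Y\in\fp.
\end{equation}

Let $S=\C^2$, with its symplectic form $\epsilon$. Identify $\H\otimes\C$ with $S\otimes S$, so that the $I_a$ act on the first factor and $1\in\H$ spans $\Lambda^2S$. The complexified tangent space is then $S\otimes E$, where $E\coloneqq S\otimes\fp_\C$. A hyperk\"ahler curvature tensor takes the value $\epsilon(s_1,s_2)\epsilon(s_3,s_4)\varrho(e_1,e_2,e_3,e_4)$ on the vectors $s_i\otimes e_i$, for some $\varrho\in S^4E^*$ \cite{sal82}. So $D$ corresponds to a tensor
$$\delta\in(S^*\otimes E^*)^{\otimes k}\otimes S^4E^*.$$
By the Ricci identities and the induction hypothesis, $\delta$ is symmetric in its $k$ derivative slots. If $k\ge1$, apply the second Bianchi identity to $s\otimes e$, $s\otimes e'$, $s'\otimes e''$ with $\epsilon(s,s')\neq0$. It shows that the $E$-argument of a derivative slot can be exchanged with an argument of $S^4E^*$. Hence $\delta$ is symmetric in all its $k+4$ arguments from $E$.

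Since $X\in\fp$ corresponds to an element of $\Lambda^2S\otimes\fp$, equation \eqref{vanish} says that
$$\delta(\ldots,s\otimes X,s'\otimes Y,\ldots)=\delta(\ldots,s'\otimes X,s\otimes Y,\ldots)$$
for two of the $E$-arguments, and hence for any two. It follows that $\delta$ is symmetric in the $k+4$ factors $\fp_\C$ alone. For fixed arguments from $S$, it is therefore an invariant symmetric form on $\fp$ which vanishes on $\fa$. So $\delta=0$, and the induction is complete.

Ricci-flat metrics are real analytic, so $\exp_{p'}\circ\exp_p^{-1}$ is a local isometry \cite[Ch.~VI, \S7]{kn63}. It preserves the $I_a$ because they are parallel. It preserves the $X^\#$ because a Killing field is determined by its $1$-jet.
\end{proof}

\subsection{An envelope is determined by its datum}\label{injective}

Let $M$ and $M'$ be envelopes with the same datum. By Theorem \ref{toric}, their sections are $T$-equivariantly isomorphic near the base points. The sections are totally geodesic, so Proposition \ref{jets} applies with $U=K\times K$, $H=\Delta K$, $\fp=\fk\oplus0$ and $\fa=\ft\oplus0$. By completeness and analyticity, the local isometry extends to the universal covers \cite[Ch.~VI, \S6]{kn63}, which we identify.

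The universal cover of $K\times K$ acts on this common cover, and $\pi_1(K\times K)$ acts by deck transformations over both $M$ and $M'$. The quotient by $\pi_1(K\times K)$ is an envelope $\hat M$ which covers $M$ and $M'$ equivariantly. So it suffices to show that such a covering $\pi:\hat M\to M$ has degree one.

The induced covering of sections $\hat\Sigma\to\Sigma$ has degree one, since in each section the zero level of the moment map is a single free orbit. Let $x\in\Sigma\cap M^{\mathrm{rs}}$ and $y\in\pi^{-1}(x)$. By Lemma \ref{dense}, $y=(g_1,g_2)\hat x$ with $\hat x\in\hat\Sigma$. Both $g_1$ and $g_2$ take $\mu^+_\C(\hat x)$ to $\mu^+_\C(x)$, and these are regular elements of $\ft^*_\C$. So $g_1,g_2$ normalize $T_\C$, and $g_1g_2^{-1}\in T_\C$. Such pairs preserve $\hat\Sigma$, so $y\in\hat\Sigma$. Hence $\pi^{-1}(x)$ is one point. This proves the injectivity in Theorem \ref{main}.

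\subsection{Symmetric spaces}

We now prove Theorem \ref{symm}. Let $\fk=\fh\oplus\fp$ be the eigenspace decomposition and let $\fa\s\fp$ be maximal abelian. Let $\Gamma$ be the group of automorphisms of $\fk$ which commute with the involution and fix $\fa$ pointwise.

\begin{lemma}\label{fixed}
We have $\fp^\Gamma=\fa$.
\end{lemma}

\begin{proof}
The group $\Gamma$ preserves each restricted root space $\fp_\alpha$, and we show that $\fp_\alpha^\Gamma=0$. If $\dim\fp_\alpha>1$, the centralizer of $\fa$ in $H$ is transitive on the unit sphere of $\fp_\alpha$, by Kostant's transitivity theorem.

Suppose that $\dim\fp_\alpha=1$. If $\alpha/2$ is not a root, then $\alpha$ belongs to a system of simple roots. So some homomorphism from the restricted root lattice to $\{\pm1\}$ sends $\alpha$ to $-1$, and it defines an element of $\Gamma$. If $\alpha/2$ is a root, then by the table of multiplicities \cite[Ch.~X]{hel78} the irreducible factor in question is Hermitian, with complex structure $J$, and $\fp_\alpha\s J\fa$. In that factor, we may assume that $\fa$ is spanned by vectors $e_\gamma-e_{-\gamma}$ from a Chevalley basis, for strongly orthogonal non-compact roots $\gamma$. The Chevalley involution fixes these vectors and reverses $J$, so it acts by $-1$ on $\fp_\alpha$.
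\end{proof}

\begin{proof}[Proof of Theorem \ref{symm}]
Let $M$ be $T^*(G/H_\C)$ with a structure as in the theorem, and let $p$ be the zero covector at the identity coset. Note that $M$ is simply connected. By averaging, $\omega_a=d\theta_a$ with $\theta_a$ invariant, and $\mu_a^X\coloneqq-\theta_a(X^\#)$ is a moment map. There are no non-zero invariant $1$-forms on $K/H$, so $\mu(p)=0$. We are thus in the setting of \S\ref{jetsection}, with $U=K$.

For $\gamma\in\Gamma$, apply Proposition \ref{jets} to $M$ and to $M$ with the action twisted by $\gamma$. We get an automorphism of the hyperk\"ahler manifold $M$ which fixes $p$, commutes with the torus $\exp\fa$, and has differential $1\otimes\gamma$. Let $\Sigma$ be the component through $p$ of the common fixed set of these automorphisms. By Lemma \ref{fixed}, $T_p\Sigma=\H\otimes\fa$. So Theorem \ref{toric} applies to $\Sigma$ and a finite quotient of $\exp\fa$.

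At a zero of $u^\#$ we have $\mu^u=0$, so every flat would contain $0$. But the stabilizer of $p$ is finite, so there are no flats and $V$ is constant. Hence $\Sigma$ is flat, and the fields $X^\#$ for $X\in\fa$ are parallel on it. By Proposition \ref{jets}, $M$ is now determined by the metric of the orbit $K/H$.

The quotient of $\M$ by $1\times H$ is complete and is equivariantly diffeomorphic to $T^*(G/H_\C)$ \cite{may19}. Its K\"ahler forms are exact, since invariant primitives of those of $\M$ descend. It induces on $K/H$ the quotient of the bi-invariant metric of $K$, and every invariant metric on $K/H$ is of this form.
\end{proof}

\section{Construction of the envelopes}\label{existence}

It remains to realize every datum. We treat a single $W$-orbit of flats first, then finitely many, and finally infinitely many.

\subsection{Orbits of flats}

Let $\Pi(u,\lambda)$ be a flat of a datum. The span $\ft_u$ of $Wu$ is rational and $W$-invariant. So it is the Lie algebra of a maximal torus of a closed connected normal subgroup $K_u\s K$.

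\begin{lemma}\label{list}
The pair $(K_u,Wu)$ is isomorphic to one of those in \eqref{table}.
\end{lemma}

\begin{proof}
We may assume that $K=K_u$. By (a), every basis of $\ft$ contained in $Wu$ is a basis of $\Lambda$. If $\xi\in\ft^*$ equals $1$ on a subset of $Wu$, the corresponding flats all contain $\xi\otimes\lambda$, so the subset is linearly independent. We shall read off the coroots from the reflections, using that $v-s_\alpha v\in\Z\alpha^\vee$ for $v\in\Lambda$.

If $u$ has a non-zero central component, some $\xi$ equals $1$ on all of $Wu$. Then $Wu$ is a basis $\{e_i\}$ of $\Lambda$. The reflections are transpositions and generate a transitive group. So the coroots are the $e_i-e_j$, and $K=\U(n)$.

Otherwise, $K$ is semisimple, $0$ is interior to the convex hull $P$ of $Wu$, and all proper faces of $P$ are simplices. In rank one, $P$ is a segment, which we count as a cross-polytope. In rank two, $Wu\s\{\pm a,\pm b,\pm(a+b)\}$ for some basis $a,b$ of $\Lambda$. So $P$ is a triangle, a square, or a hexagon. In the last case $W$ has type $G_2$ or $A_2$, and as it is transitive on the vertices, we get one of the last two rows of \eqref{table}.

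In higher rank, take $u$ dominant and mark the simple roots which do not vanish on it. For a proper set $J$ of simple roots, $W_Ju$ is the vertex set of a proper face, so it is affinely independent. Taking $|J|=2$, we see that exactly one node is marked, so the Dynkin diagram is connected. Moreover, every proper connected subdiagram containing the marked node is of type $A$, with the mark at an end. This leaves an end node of $A_n$, and the first node of $B_n$, $C_n$ or $D_n$ (including $D_3=A_3$, and up to triality). So $P$ is a simplex or a cross-polytope.

A simplex gives $\PU(n)$. For a cross-polytope, $\Lambda=\Z^n$ and $W$ has type $B_n$ or $D_n$. The only freedom is whether the reflection $e_i\mapsto-e_i$, if present, has coroot $e_i$ or $2e_i$. This gives $\Sp(n)$, $\SO(2n+1)$ or $\SO(2n)$.
\end{proof}

\subsection{The classical blocks}

The next two subsections prove the following.

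\begin{proposition}\label{blocks}
For each pair $(K,Wu)$ in \eqref{table} and each $\lambda\ne0$, there is an envelope $B$ of $K$ with $Q=0$ and $\F=W\cdot\Pi(u,\lambda)$. For all but at most two complex structures, $B$ is an affine variety with an algebraic action of $G\times G$.
\end{proposition}

By scaling the metric and rotating the complex structures, it is enough to treat one value of $\lambda$.

For $\U(n)$, take the flat space $T^*\Mat_n(\C)$ with base point $(1,0)$. Its section is the space $\H^n$ of pairs of diagonal matrices, whose potential is $\frac12\sum e_i\otimes e_i/|\tau(e_i)-\lambda|$. For $\PU(n)$, take the hyperk\"ahler quotient of this block by the scalars, at the level of the base point. This restricts the potential to $\sum\tau(e_i)=0$, as required.

The other blocks come from the Nahm equations on a half-line. Let $K'$ be a compact connected Lie group with complexification $G'$, let $\zeta\in\fk'$, and let $\sigma:\mathfrak{su}(2)\to\fk'$ be a homomorphism. Let $(e,h,f)$ be the associated $\fsl_2$-triple and $\cS\coloneqq e+\ker\operatorname{ad}f$ its Slodowy slice. Let $\N(K',\sigma,\zeta)$ be the space of solutions on $(0,\infty)$ with $A_0=0$ which have a pole of residue $\sigma$ at $0$ and differ from a conjugate of $(\zeta,0,0)$ by $o(1/t)$ at infinity. The centralizer of $\sigma$ in $K'$ acts on it by conjugation.

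\begin{theorem}[Kronheimer \cite{kro90}, Biquard \cite{biq96}, Kovalev \cite{kov96}, Bielawski \cite{bie96,bie97,bie17}]\label{nahm}
The $L^2$ metric on $\N(K',\sigma,\zeta)$ is complete and hyperk\"ahler, and the centralizer of $\sigma$ preserves this structure. For each complex structure other than $\pm I_1$, the space is equivariantly biholomorphic to $\cS\cap G'\cdot c\zeta$ for some $c\in\C^*$. If $K'=\SU(m)$, $\sigma$ is subregular, and $\zeta$ is regular, it is an \textup{ALE} space of type $A_{m-1}$.\qed
\end{theorem}

Let $L$ be the centralizer of a torus commuting with $\sigma$. The solutions fixed by the torus are those with values in $\Lie(L)$. So each component of the fixed set is, with its induced metric, a component of $\N(L,\sigma,\zeta')$ for some conjugate $\zeta'$ of $\zeta$. Note also that the groups $K\times K$ below are semisimple, so their actions have moment maps.

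For $K=\SO(n)$ or $\Sp(n)$, embed $K\times K$ block-diagonally in $K'=\SO(2n)$ or $\Sp(2n)$. Take $\sigma=0$ and $\zeta=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. The orbit $G'\cdot\zeta$ has complex dimension $2\dim K$, and the constant solution $(\zeta,0,0)$ has stabilizer $\Delta K$. So we have an envelope. If $K$ has rank $m$, the centralizer of $\Delta T$ is $\U(2)^m$, with an extra factor $\SO(2)$ in the odd orthogonal case. Hence the section is a product of $m$ Eguchi--Hanson spaces. The $i$th circle of $T$ acts effectively on the $i$th factor, through $\diag(z,1)\in\U(2)$. So $Q=0$ and there are $2m$ flats with normals $\pm e_i$. They must form a single $W$-orbit.

\subsection{The exceptional blocks}

In each of the two cases we find a point $p\in\cS\cap G'\cdot c\zeta$ with stabilizer $\Delta K$, and we let $B$ be its component in $\N(K',\sigma,\zeta)$. We use that a subgroup of $K\times K$ containing $\Delta K$ has the form $\Delta K\cdot(N\times1)$ with $N$ normal in $K$. Let $\fz\s\fg'$ be the subalgebra fixed by $\Delta K$, and let $L_0\s K'$ be the centralizer of $T\times T$.

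\subsubsection*{The case $K=\SU(3)$}
For three-dimensional spaces $E_0,E_1,E_2$, we have
$$\fe_6=\fsl(E_0)\oplus\fsl(E_1)\oplus\fsl(E_2)\oplus\bigl(E_0\otimes\Hom(E_2,E_1)\bigr)\oplus\bigl(E_0^*\otimes\Hom(E_1,E_2)\bigr).$$
Let $K\times K=\SU(E_1)\times\SU(E_2)$, let $\sigma$ be principal in $\fsl(E_0)$, and let $\zeta=i\diag(1,1,-2)\in\fsl(E_0)$. Then $L_0$ has type $A_2$. The slice $\cS$ has dimension $36$ and the centralizer of $\zeta$ has dimension $20$. So $\cS\cap G'\cdot c\zeta$ has dimension $16=2\dim K$.

Here $\fz=\fsl(E_0)\oplus E_0\oplus E_0^*$ has type $G_2$, and both $e$ and $\zeta$ have $10$-dimensional orbits in it. The closure of the cone over the orbit of $\zeta$ contains a nilpotent orbit of the same dimension, which can only be that of $e$. The orbits meeting $\cS\cap\fz$ fill an open cone containing $e$. So the orbit of $c\zeta$ in $\fz$ meets $\cS$ at some point $p$.

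The elements of that orbit which lie in $\fsl(E_0)$ are $\SL(E_0)$-conjugate to $\pm c\zeta$, whereas all elements of $\cS\cap\fsl(E_0)$ are regular in $\fsl(E_0)$. So $p\notin\fsl(E_0)$, and the centre of $K\times1$ does not fix $p$. Every non-trivial normal subgroup of $K$ contains the centre, so the stabilizer of $p$ is $\Delta K$.

\subsubsection*{The case $K=G_2$}
Write $\fe_8=\fso_{16}\oplus S^+$, with $S^+$ a half-spin representation, and let $K\times K$ act on $\R^{16}=\R^7\oplus\R^7\oplus\R^2$. Then $S^+$ consists of two copies of $(\C\oplus\C^7)\boxtimes(\C\oplus\C^7)$, with opposite weights for $\fso_2$. The invariants of $K\times K$ in $\fe_8$ therefore form an $\fsl_2$, which we take as $\sigma$, with $h\in\fso_2$. The weights of $h$ are $0$ on $\fso_{14}\oplus\fso_2$, $\pm2$ on $S^+$, and $\pm4$ on $\C^{14}\otimes\C^2$. So $\dim\cS=92$. On the invariants of $T\times T$, the weights $0,2,4$ have multiplicities $8,4,2$. Hence $L_0$ has type $2A_2$ and $\sigma$ is principal in it.

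Identify $\R^{16}$ with $\C^7\oplus\C$, where $\C^7=\R^7\oplus i\R^7$, and let $\zeta$ act by $i$ on $\C^7$ and by $5i$ on $\C$. Take $S^+=\Lambda^{\mathrm{even}}\C^8\otimes\det^{-1/2}\cong\bigoplus_{k=0}^7\Lambda^k\C^7$. The weight of $-i\zeta$ on the $k$th summand is $k-6$ for even $k$ and $k-1$ for odd $k$. So the centralizer of $\zeta$ has dimension $49+1+7+7=64$, and $\cS\cap G'\cdot c\zeta$ has dimension $28=2\dim K$.

The algebra $\fz$ is spanned by $h$, $\zeta$, and one vector in $\Lambda^k\C^7$ for each $k=0,3,4,7$. So $\fz\cong\fsl_2\oplus\fsl_2$, with $\sigma$ principal and $\zeta$ regular. By Kostant's theorem, the orbit of $c\zeta$ in $\fz$ meets $\cS$ at a point $p$. It is not fixed by $K\times K$, because semisimple elements of $\sigma(\fsl_2)$ have centralizers of dimension at least $92$. As $G_2$ is simple with trivial centre, the stabilizer of $p$ is $\Delta K$.

\medskip
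In both cases $B$ is an envelope, and we must compute its datum.

\begin{lemma}\label{fixedpoint}
The torus $T\times T$ has a fixed point in $B$.
\end{lemma}

\begin{proof}
Let $P\s G'$ be a parabolic subgroup whose Levi factor is the centralizer of $\zeta$, and let $\mathfrak n$ be its nilradical. Let $Y$ be the preimage of $\cS$ under the projective map $G'\times_P(\C\zeta\oplus\mathfrak n)\to\fg'$. Since $\cS$ is transverse to the adjoint orbits, $Y$ is smooth and the coefficient of $\zeta$ is a submersion $z:Y\to\C$. We have $z^{-1}(c)=\cS\cap G'\cdot c\zeta$. The $\C^*$-action contracting $\cS$ to $e$ lifts to $Y$, commutes with $T\times T$, and rescales $z$.

The component $Y_0$ of $Y$ containing $B$ thus meets the fibre over $e$, which is projective. So it has a $T\times T$-fixed point, by Borel's theorem. The invariant function $z$ is still a submersion on the fixed set, so there is a fixed point in $Y_0\setminus z^{-1}(0)$. This set is connected, so it equals $\C^*\cdot B$.
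\end{proof}

By Lemma \ref{fixedpoint}, $B$ is not Kronheimer's space, so by \S\ref{injective} it has a flat $\Pi$. Let $m\ge1$ be the number of $W$-orbits of flats. By Lemma \ref{list}, each orbit consists of three pairs of parallel flats, in the same three directions. The preimage $F\s\Sigma$ of $\Pi$ is a four-dimensional component of the fixed set of a three-dimensional subtorus of $T\times T$. It contains exactly $4m$ fixed points of $T\times T$, one for each flat crossing $\Pi$.

On the other hand, $F$ is a component of $\N(L,\sigma,\zeta')$, where $L$ contains $L_0$ as a Levi subgroup of corank one. So $L$ has type $A_2+A_1$ or $A_3$ in $E_6$, and type $2A_2+A_1$, $A_3+A_2$ or $A_5$ in $E_8$. A simple factor in which $\sigma$ is principal contributes a point. In the remaining factor, $e$ has Jordan type $(1,1)$, $(3,1)$ or $(3,3)$. Since $\dim_\C F=2$, the element $\zeta'$ is regular there in the first two cases, and has eigenvalue multiplicities $(2,2,1,1)$ in the third.

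The fixed points of $T\times T$ correspond to the ways of distributing these eigenvalues among the Jordan blocks with no repetition inside a block. There are $2$, $4$ and $2$ of them, respectively. Hence we are in the second case, $m=1$, and $F$ is an ALE space of type $A_3$. The non-zero Killing fields induced by $T$ on $F$ are therefore unbounded. If $Q$ were non-zero, it would be positive definite, as $W$ acts irreducibly. Then $V\ge Q$ would bound these fields on $\Sigma$. So $Q=0$, and Proposition \ref{blocks} is proved.

\subsection{Stabilizers}

To glue blocks smoothly, we must control their stabilizers away from the section. For an envelope with flats $\F$, a chosen complex structure, and $\tau\in\ft_\C^*$, let $T(\F,\tau)\s T_\C$ be the subtorus generated by those $u$ for which $\Pi(u,\lambda)\in\F$ and $\tau(u)=\lambda_\C$. We write $\eta_s$ for the semisimple part of $\eta\in\fg^*\cong\fg$, and $\sim$ for simultaneous conjugacy.

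\begin{lemma}\label{stabilizers}
Let $B$ be an envelope which, in the chosen complex structure, is an affine variety with an algebraic action of $G\times G$. Suppose that $(a,b)\in K\times K$ fixes $y\in B$. Then there are $\tau\in\ft^*_\C$ and $a_0,b_0\in T_\C$ with
$$(a,\mu^+_\C(y)_s)\sim(a_0,\tau),\qquad(b,\mu^-_\C(y)_s)\sim(b_0,\tau),\qquad a_0b_0^{-1}\in T(\F,\tau).$$
\end{lemma}

\begin{proof}
We use Luna's criterion \cite{lun75}: a point fixed by a reductive subgroup of $G^2$ has a closed $G^2$-orbit if and only if its orbit under the centralizer of that subgroup is closed.

Let $\tau\in\ft_\C^*$. Write its stabilizer as $L_\C$ with $T\s L\s K$, and let $Z$ be the connected centre of $L$. The component $\Sigma_L\s\Sigma$ through $p$ of the fixed set of $\Delta L$ has dimension $4\dim Z$. Theorem \ref{toric} for $Z$ shows that $\mu_\C^+$ takes the value $\tau$ on $\Sigma_L$. Choose a point $x_\tau$ of this fibre whose $Z_\C$-orbit is closed. The connected centralizer of $\Delta L_\C$ is $Z_\C^2$, so $G^2\cdot x_\tau$ is closed.

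These are all the closed orbits. Indeed, the generic fibre of $\mu^+_\C$ on $\Sigma$ is a single $T_\C$-orbit. So on $\Sigma$, a $G^2$-invariant polynomial is a continuous $W$-invariant function of $\mu_\C^+$. By Lemma \ref{dense}, it is a function of the conjugacy class of $(\mu^+_\C)_s$ on all of $B$. The claim follows, since invariants separate closed orbits.

Let $C\s G^2$ be the centralizer of $(a,b)$, and let $y'$ be a point of the closed $C$-orbit in $\overline{C\cdot y}$. By Luna's criterion, $y'\in G^2\cdot x_\tau$ for some $\tau$. The element $\mu_\C(y')$ is semisimple and lies in $\overline{C\cdot\mu_\C(y)}$, so it is $C$-conjugate to $\mu_\C(y)_s$. We may therefore replace $y$ by $x_\tau$, and $(a,b)$ by a semisimple element of $G^2$ fixing $x_\tau$.

The stabilizer of $x_\tau$ lies between $\Delta L_\C$ and $L_\C^2$. So it is $\{(l,l'):ll'^{-1}\in N\}$ for a closed normal subgroup $N\s L_\C$. Conjugate $a$ and $b$ in $L_\C$ to elements $a_0,b_0\in T_\C$. Their images in $L_\C/N$ are conjugate, and hence are related by the Weyl group of $L$. So we can arrange that $a_0b_0^{-1}\in N\cap T_\C$. This group is the stabilizer of $x_\tau$ in $T_\C$. As for any Hamiltonian torus action on a K\"ahler manifold, it is the complexification of the stabilizer in $T$. By Theorem \ref{toric}, it is contained in $T(\F,\tau)$.
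\end{proof}

\subsection{Gluing finitely many blocks}\label{finite}

Let $(Q,\F)$ be a datum with finitely many $W$-orbits of flats $\F_1,\ldots,\F_n$. Let $K_j$ be the normal subgroup and $(B_j,p_j)$ the block attached to $\F_j$.

The image of $Q:\ft^*\to\ft$ is a Cartan subalgebra of an ideal $\fk_0\s\fk$, and $Q^{-1}$ extends to an invariant inner product on $\fk_0$. Let $K_0$ be the connected Lie subgroup with Lie algebra $\fk_0$, and let $(B_0,p_0)$ be its Kronheimer space, which is a point if $Q=0$. The subgroup $K_0$ need not be closed, and we give it its Lie group topology. In all cases $B_0$ is covered by the product of the Kronheimer space of $[K_0,K_0]$ with a flat space. So it is complete, and $K_0$ acts freely and properly on either side.

The group $\hat K_j\coloneqq\{(a,b)\in K\times K:ab^{-1}\in K_j\}$ is generated by $K_j\times K_j$ and the diagonal copy of the centralizer of $K_j$. We let the latter act trivially on $B_j$. This is consistent, since the diagonal centre of $K_j$ acts trivially on $T_{p_j}B_j$ and hence on $B_j$. Then
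$$\G\coloneqq\{(k_0,\ldots,k_{n+1})\in K^{n+2}:(k_j,k_{j+1})\in\hat K_j\text{ for all }j\}$$
acts properly on $B_0\times\cdots\times B_n$, with a moment map vanishing at $(p_j)$. Let $\G^0$ be the subgroup where $k_0=k_{n+1}=1$. Since $V(0)>0$, the $K_j$ generate $K$, so $\G/\G^0=K\times K$.

The Lie algebra of $\G^0$ is the kernel of the map
$$\bigoplus_j\Lie(\hat K_j)\longrightarrow\fk^{n+2},\qquad(a_j,b_j)_j\longmapsto(a_0,a_1-b_0,\ldots,a_n-b_{n-1},-b_n),$$
which is onto by a dimension count. Dually, $(x_j)$ is in the zero level of the moment map of $\G^0$ if and only if there are $\xi_0,\ldots,\xi_{n+1}\in\fk^*\otimes\R^3$, necessarily unique, such that
\begin{equation}\label{matching}
\xi_j|_{\fk_j}=\mu^+(x_j),\qquad\xi_{j+1}|_{\fk_j}=\mu^-(x_j),\qquad\xi_j=\xi_{j+1}\text{ on the centralizer of }\fk_j.
\end{equation}

\begin{lemma}\label{free}
The group $\G^0$ acts freely on this zero level.
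\end{lemma}

\begin{proof}
Choose a generic complex structure, so that $B_1,\ldots,B_n$ are affine. If some flats $\Pi(u_i,\lambda_i)$ have no common point, there is a relation $\sum c_iu_i=0$ with $\sum c_i\lambda_i\ne0$. As $\F$ is finite, we may assume that the hyperplanes $\tau(u_i)=(\lambda_i)_\C$ then have no common point either. By (a), the product of the tori $T(\F_j,\tau)$ is direct for every $\tau\in\ft^*_\C$.

Let $(k_j)\in\G^0$ fix a solution $(x_j)$ of \eqref{matching}, and let $\eta_j$ be the semisimple part of $(\xi_j)_\C$. Since $K_0$ acts freely on $B_0$, we have $k_1=1$. Let $t_1\coloneqq1$ and choose $\tau\in\ft_\C^*$ conjugate to $\eta_1$. We construct $t_2,\ldots,t_{n+1}\in T_\C$ inductively, with
$$(k_j,\eta_j)\sim(t_j,\tau)\qquad\text{and}\qquad t_jt_{j+1}^{-1}\in T(\F_j,\tau).$$

Let $K_j'$ be a closed connected normal subgroup with $\fk=\fk_j\oplus\fk_j'$. Write $k_j=ac$ and $k_{j+1}=bc$, with $a,b\in K_j$ and $c\in K'_j$. Then $(a,b)$ fixes $x_j$. The elements $\eta_j$ and $\eta_{j+1}$ have the same restriction $\eta'$ to $\fk'_j$, and $c$ fixes $\eta'$ by the induction hypothesis. The stabilizer of $\eta'$ in $(K_j')_\C$ is connected, so $(c,\eta')$ can be conjugated into the maximal torus and its dual Lie algebra. Combining this with Lemma \ref{stabilizers} for $B_j$, we get
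$$(k_j,\eta_j)\sim(t,\tau'),\qquad(k_{j+1},\eta_{j+1})\sim(t',\tau'),\qquad tt'^{-1}\in T(\F_j,\tau').$$
The pairs $(t,\tau')$ and $(t_j,\tau)$ are conjugate, so some $w\in W$ takes the first to the second. Put $t_{j+1}\coloneqq wt'$.

Finally, $t_{n+1}=1$, so $\prod_{j=1}^nt_jt_{j+1}^{-1}=1$. The product of tori is direct, so all $t_j$, and hence all $k_j$, are equal to $1$.
\end{proof}

Let $M$ be the component of $p\coloneqq[(p_j)]$ in the hyperk\"ahler quotient by $\G^0$. By Lemma \ref{free} and \cite{hit87}, it is a complete hyperk\"ahler manifold. Its dimension is $4\dim K$, since $\dim\G^0=\sum\dim K_j-\dim K$. The group $K\times K$ acts with moment map $(\xi_0,-\xi_{n+1})$. The stabilizer of $(p_j)$ in $\G$ consists of the constant sequences, so that of $p$ is $\Delta K$. Thus $M$ is an envelope.

Perform the same construction with the sections $\Sigma_j\s B_j$ and the group $\G^0\cap T^{n+2}$. The result has dimension $4\dim T$ and maps to the fixed set of $\Delta T$ in $M$, preserving the K\"ahler forms and moment maps. So it is isomorphic to the section of $M$ near $p$. The norm $|X^\#|$ on $\ft$ is then the quotient norm for the sum map $\bigoplus(\ft\cap\fk_j)\to\ft$. Passing to dual norms, the potential of $M$ near $0$ is the sum of the potentials of the $B_j$. By analyticity, $M$ has datum $(Q,\F)$.

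\subsection{Gluing infinitely many blocks}

Let $\F$ have infinitely many orbits $\F_j=W\cdot\Pi(u_j,\lambda_j)$, and let $\ell_j\coloneqq|\lambda_j|^{-1}$, so that $\sum\ell_j<\infty$. There is $n_0$ such that $(Q,\F_1\cup\cdots\cup\F_n)$ is a datum for all $n\ge n_0$. Let $(M_n,p)$ be its envelope from \S\ref{finite}. We show that a subsequence converges.

Fix a radius $\rho$. All constants below may depend on $\rho$, but not on $j$ or $n$. Uniformity in $j$ holds because $B_j$ is obtained from one of finitely many blocks by rotating the complex structures and multiplying the metric by $|\lambda_j|$.

First we bound the moment maps. Let $d_j$ be the distance from $p_j$. The moment map $\mu^+-\mu^-$ of $\Delta K_j$ vanishes to second order at the fixed point $p_j$. By scaling,
$$|\mu^+-\mu^-|\le Cd_j^2\qquad\text{and}\qquad|d(\mu^+-\mu^-)|\le Cd_j\qquad\text{where }d_j\le\rho+1.$$
By lifting paths horizontally, a point of $M_n$ at distance $d$ from $p$ has a representative $(x_j)$ with $\sum d_j(x_j)^2\le d^2$. In \eqref{matching}, $\xi_{n_0+1}$ is a linear function of the moment maps of $x_0,\ldots,x_{n_0}$, and each later increment $\xi_j-\xi_{j+1}$ is given by $(\mu^+-\mu^-)(x_j)$. Summing, we obtain a constant $b$ with
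\begin{equation}\label{bound}
|\mu^-|+|d\mu^-|\le b\qquad\text{on }\Omega_n\coloneqq(K\times K)\cdot\{x\in M_n:d(p,x)<\rho+1\}.
\end{equation}

Next we describe the distant blocks. The exponential of the normal space to the orbit of $p_j$ gives a local section $s_j$ of $\mu^+$ on $B_j$, which is equivariant for the diagonal action of $K$. For some $\e>0$, it is defined on the ball of radius $\e|\lambda_j|$, and $1\times K_j$ acts freely along its image. For large $j$, the $(1\times K_j)$-saturation of the image contains $\{d_j\le\rho\}$. We extend $s_j$ to a ball in $\fk^*\otimes\R^3$ by composing with restriction to $\fk_j$. Let $\Phi_j(\xi_j)$ be the element $\xi_{j+1}$ determined by \eqref{matching} when $x_j=s_j(\xi_j)$. By scaling again,
\begin{equation}\label{small}
\Phi_j-\mathrm{id}=O(\ell_j)\qquad\text{and}\qquad s_j^*\omega_a=O(\ell_j)
\end{equation}
in every $C^k$ norm on the ball of radius $b+1$.

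Fix a large $m$. For $x\in\Omega_m$, let $\xi_{m+1}\coloneqq\mu^-(x)$ and $\xi_{j+1}\coloneqq\Phi_j(\xi_j)$. By \eqref{bound} and \eqref{small}, these elements stay in the ball of radius $b+1$, and they are bounded in every $C^k$ norm as functions of $\xi_{m+1}$. For $n>m$, define the $K\times K$-equivariant map
$$\iota_n:\Omega_m\longrightarrow M_n,\qquad x\longmapsto[x,s_{m+1}(\xi_{m+1}),\ldots,s_n(\xi_n)].$$
It is injective: if $(k_j)\in\G^0$ relates two such sequences, then $k_{n+1}=1$ forces $k_n=1$, and so on down to $k_{m+1}=1$. A point of $M_n$ within distance $\rho$ of $p$ lies in the image of the compact set $(K\times K)\cdot\{d(p,\cdot)\le\rho\}\s\Omega_m$. To see this, take its representative $(x_j)$ as above, and move $x_{m+1},\ldots,x_n$ successively into the images of the $s_j$ by an element of $\G$ with $k_0=\cdots=k_{m+1}=1$.

The K\"ahler forms pull back to
$$\iota_n^*\omega_a=\omega_a+\sum_{j=m+1}^n\xi_j^*s_j^*\omega_a.$$
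By \eqref{bound} and \eqref{small}, the sum converges smoothly as $n\to\infty$, and its norm is at most $C\sum_{j>m}\ell_j$, with $C$ independent of $m$. For large $m$, these forms and their limits are therefore non-degenerate. The three K\"ahler forms determine the metric algebraically. So the $\iota_n$ are open embeddings, and the metrics $\iota_n^*g$ converge smoothly to a Riemannian metric on $\Omega_m$.

It follows that the curvature of $M_n$ and its derivatives are bounded on each ball about $p$, uniformly in $n$, and that the injectivity radius at $p$ is bounded below. By Cheeger--Gromov compactness, a subsequence of $(M_n,p)$ converges smoothly to a complete connected manifold $(M,p)$. After passing to a further subsequence, the complex structures, actions, and moment maps converge as well. Near the orbit of $p$, the limit is $\Omega_m$ with the limit structure just constructed. So $p$ has stabilizer $\Delta K$, and the potential of $M$ near $0$ is the limit of those of the $M_n$. Hence $M$ is an envelope with datum $(Q,\F)$, and Theorem \ref{main} is proved.

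\end{document}
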